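\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\DK}{D_{\mathrm{KPZ}}}
\newcommand{\DE}{D_{\mathrm{EW}}}
\newcommand{\dk}{d_{\mathrm{KPZ}}}
\newcommand{\de}{d_{\mathrm{EW}}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Var}{\operatorname{Var}}
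\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Gaussian structure in the KPZ fixed point at all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a given time, the KPZ fixed point has every almost sure local property of Brownian motion. Such properties can fail at exceptional times. We show that these times are controlled, whatever the property, by a Gaussian process: the Edwards--Wilkinson equation. Let $A$ be any Borel set of profiles on a compact interval, and let $d$ be the Hausdorff dimension of the set of times that the Edwards--Wilkinson equation spends in $A$. If $d<1/6$, the KPZ fixed point never visits $A$. If $d>1/4$, it visits $A$ at a set of times whose dimension lies between $(4d-1)/3$ and $(6d-1)/5$. The lower bound and the threshold $1/4$ are sharp. We also compare hitting probabilities, give a criterion for the existence of exceptional times that involves only Brownian motion, and show that the KPZ fixed point has points of increase at a set of times of dimension one.

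These results rest on an inequality that is uniform over observables. Up to constants and negligible errors, the mean square change of any observable under the KPZ fixed point in time $t$ lies between its mean square changes under the Edwards--Wilkinson equation in times $t^{4/3+o(1)}$ and $t^{6/5-o(1)}$. Both exponents are optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{KPZ universality and Brownian comparison}
One-dimensional random interfaces have two basic scaling limits. When the growth rate does not depend on the local slope, the expected limit is the Edwards--Wilkinson equation, or additive stochastic heat equation,
\[
\partial_tZ=\partial_x^2Z+2\dot W,
\]
where $\dot W$ is space-time white noise. When the growth rate depends nonlinearly on the slope, the expected limit is the Kardar--Parisi--Zhang (KPZ) fixed point \cite{MQR}. In terms of the directed landscape $\cL$ of \cite{DOV}, the fixed point with initial condition $f$ is given \cite{NQR} by
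\begin{equation}\label{e.var}
h^f_t(y)=\sup_{x\in\R}\big(f(x)+\cL(x,0;y,t)\big).
\end{equation}
Up to a shift in height, both evolutions preserve the law $\nu$ of two-sided Brownian motion of rate two. We write $Z$ and $h$ for the two processes started from $\nu$. Their dynamics are very different. The first is linear, Gaussian and reversible, and scales time as the square of space. The second has none of these properties, and its dynamic exponent is $3/2$.

Calvert, Hammond and Hegde \cite{CHH} proved that an event of Brownian probability $p$ has probability at most $p^{1-o(1)}$ for the narrow wedge fixed point at a given time. Their theorem is useful because the event is arbitrary: a question about the fixed point is exchanged for a Gaussian calculation. A comparison at a given time does not, however, determine what the evolution can do. For example, the maximum of a Brownian path is attained only once, but there are random times at which the fixed point has two or three maximisers \cite{CHHM,D1}.

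In this article we prove a Gaussian comparison that holds at all times simultaneously, and in which the event is still arbitrary.

\subsection{Main results}
Let $\cC$ be the space of continuous functions on $[-1,1]$ that vanish at $-1$, with the uniform norm. For $A\subseteq\cC$ and a continuous $\varphi:\R\to\R$, we write $\varphi\in A$ if the restriction of $\varphi-\varphi(-1)$ to $[-1,1]$ lies in $A$. For an evolving profile $X$, set
\[
\cT(X,A)=\{t>0:X_t\in A\}.
\]
We write $\dim$ for Hausdorff dimension, with $\dim\emptyset=-\infty$. Since the increments of $Z$ form an ergodic process in time, $\dim\cT(Z,A)$ is almost surely equal to a constant $\de(A)$ for each Borel set $A$.

Call $f:\R\to[-\infty,\infty)$ \emph{admissible} if it is upper semicontinuous, is not identically $-\infty$, and satisfies $\limsup_{|x|\to\infty}f(x)/|x|\le0$. The narrow wedge and flat initial conditions are admissible, as is almost every Brownian path.

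\begin{theorem}[Exceptional times]\label{t.main}
Let $A\subseteq\cC$ be Borel, and let $d=\de(A)$. There is a constant $\dk(A)$ such that, for every admissible $f$, almost surely $\dim\cT(h^f,A)=\dk(A)$. Moreover:
\begin{enumerate}
\item if $d<1/6$, then $\cT(h^f,A)$ is almost surely empty;
\item if $d\ge1/6$, then $\dk(A)\le(6d-1)/5$;
\item if $d>1/4$, then $\dk(A)\ge(4d-1)/3$.
\end{enumerate}
\end{theorem}

In particular, any Borel property of increments on $[-1,1]$ that the Edwards--Wilkinson equation has at all times is enjoyed by the KPZ fixed point at all positive times. The next theorem makes this quantitative. It is an all-times counterpart of the bound in \cite{CHH}.

\begin{theorem}[Hitting probabilities]\label{t.hit}
Let $h^{\mathrm{nw}}_t=\cL(0,0;\cdot,t)$. For each $\eta\in(0,1)$ there is $C<\infty$ such that, for every Borel $A\subseteq\cC$,
\[
\P\big(\exists\,t\in[0,1]:h_t\in A\big)+\P\big(\exists\,t\in[1,2]:h^{\mathrm{nw}}_t\in A\big)\le C\,\P\big(\exists\,t\in[0,1]:Z_t\in A\big)^{1-\eta}.
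\]
\end{theorem}

Both theorems come from a comparison of the rates at which observables change. We regard $\nu$ as a measure on profiles modulo additive constants, and for $g\in L^2(\nu)$ we set
\[
\DK(t;g)=\tfrac12\E\big[(g(h_t)-g(h_0))^2\big],\qquad \DE(t;g)=\tfrac12\E\big[(g(Z_t)-g(Z_0))^2\big].
\]

\begin{theorem}[Comparison of the dynamics]\label{t.forms}
For $\eta\in(0,1)$ and $N\ge1$ there is $C<\infty$ with the following property. For all $t\in(0,1]$, and all $g\in L^4(\nu)$ that depend only on increments in $[-1,1]$,
\begin{align}
\DE(t^{4/3+\eta};g)&\le C\,\DK(t;g)+Ct^N\|g\|_4^2,\label{e.lower}\\
\DK(t;g)&\le C\,\DE(t^{6/5-\eta};g)+Ct^N\|g\|_4^2.\label{e.upper}
\end{align}
The exponent $4/3$ cannot be lowered, and the exponent $6/5$ cannot be raised.
\end{theorem}

The exponent $4/3$ is the ratio of the two dynamic exponents, so scaling suggests that it should appear in both inequalities. It does not. The nonlinearity produces small deterministic changes at many locations, and some observables add these changes coherently. This is the source of $6/5$.

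\subsection{Applications}
The first application reduces the existence of exceptional times to a calculation for a single Brownian motion.

\begin{theorem}[A Brownian criterion]\label{t.crit}
Let $\mu$ be a nonzero finite measure carried by a Borel set $A\subseteq\cC$. Suppose that, for each $j\ge0$, the distribution under $\mu$ of the values at the points of $2^{-j}\Z\cap[-1,1]$ has a density $\rho_j$ with respect to the corresponding Brownian distribution, and that $\|\rho_j\|^2_{L^2(\nu)}\le C2^{\gamma j}$ for some $\gamma\in[0,2)$. Then $\de(A)\ge1-\gamma/2$. If $\gamma<3/2$, then $\dk(A)\ge1-2\gamma/3$.
\end{theorem}

Call $x\in[-\frac12,\frac12]$ a \emph{point of increase} of $\varphi$ if $\varphi(y)\le\varphi(x)\le\varphi(z)$ whenever $-1\le y\le x\le z\le1$. Brownian motion has no such point \cite{DEK}, so by \cite{SV} neither does the KPZ fixed point at a given time.

\begin{corollary}[Points of increase]\label{c.inc}
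For every admissible $f$, the set of $t>0$ at which $h^f_t$ has a point of increase almost surely has Hausdorff dimension one.
\end{corollary}

The criterion also shows that both the bound and the threshold in Theorem~\ref{t.main}(3) are sharp.

\begin{corollary}\label{c.sharp}
For each $d\in(0,1)\setminus\{1/4\}$ there is a closed set $A$ with $\de(A)=d$ such that $\dk(A)=(4d-1)/3$ if $d>1/4$, and $\dk(A)=-\infty$ if $d<1/4$.
\end{corollary}

We prove that $6/5$ is optimal for observables, but we do not prove that the bound in Theorem~\ref{t.main}(2) is attained by a set with $d<1$. Because of the loss $\eta$ in Theorem~\ref{t.forms}, the method also does not decide borderline cases such as $d=1/4$.

\subsection{Pertinent recent work}
Local absolute continuity with respect to Brownian motion was proved for the Airy$_2$ process by Corwin and Hammond \cite{CH}. It was quantified in \cite{Ham,CHH}, and Dauvergne \cite{D2} showed that the density of the parabolic process is bounded. Sarkar and Vir\'ag \cite{SV} proved absolute continuity for general initial data. Tassopoulos and Sarkar gave a quantitative form \cite{TS1} and showed that the two laws have the same null sets \cite{TS2}. These comparisons all concern a given time.

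Corwin, Hammond, Hegde and Matetski \cite{CHHM} found exceptional times with two maximisers, of dimension $2/3$. Dauvergne \cite{D1} made this an almost sure statement, found dimension $1/3$ for three maximisers, and excluded five. Both papers use Fredholm determinant estimates designed for the maximum. Properties of Brownian paths that persist at all times under a \emph{Gaussian} evolution are the subject of quasi-sure analysis; see for example \cite{Fu}.

The closest work to Theorem~\ref{t.forms} is that of Gr\"afner, Gubinelli and Perkowski \cite{GGP}, which builds on research drafts cited there. They show that the stationary slope is a weak solution of the inviscid Burgers equation. They also show that the Edwards--Wilkinson generator appears at order $t^{4/3}$ in the short-time expansion for fixed smooth cylinder functions, and that the semigroup strictly decreases the norm of every nonconstant observable. The last proof uses the observation that a local perturbation of the initial profile may have no effect at time $t$. Our Proposition~\ref{p.erase} is a quantitative use of the same phenomenon, and our Lemma~\ref{l.burgers} is a version of their weak equation, which we prove in the form that we need. The new feature of Theorem~\ref{t.forms} is that its constants do not depend on the observable, which need have no smoothness. This is what allows arbitrary null sets to be treated.

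\subsection{Method of proof}
To prove \eqref{e.lower}, divide the line into cells slightly shorter than $t^{2/3}$. A given cell is probably \emph{hidden}: it does not contribute to \eqref{e.var} for any $y$, whichever typical Brownian bridge it carries. An orthogonal decomposition then shows that an observable that changes little in time $t$ must be nearly a function of the heights at the cell boundaries. This step is in the spirit of the revealment method of Schramm and Steif \cite{SS}. Two interlaced grids convert the conclusion into a bound on $\DE$.

The same estimate shows that rapidly fluctuating observables have small time integrals, by an argument of Kipnis--Varadhan type \cite{KV}. We sum over scales, as in the second order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}, to replace the evolution of an observable by a finite-dimensional truncation of the Burgers equation. Inequality \eqref{e.upper} then reduces to a Gaussian estimate, which we prove by writing the truncated vector field as the divergence of an antisymmetric random matrix.

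To pass from observables to sets, we apply the two inequalities to hitting potentials. Dimension is measured by intersection with the range of an independent stable subordinator, a device that goes back to Hawkes \cite{Haw}.

\subsection{Organization of the article}
Section~\ref{s.app} derives the two corollaries. Section~\ref{s.setup} records notation and the results that we quote. Sections~\ref{s.lower} and~\ref{s.upper} prove \eqref{e.lower} and \eqref{e.upper}. Section~\ref{s.sets} treats exceptional times for the stationary process, and Section~\ref{s.general} extends the conclusions to other initial conditions. The optimality of the exponents is proved in Appendix~\ref{a.opt}.

\section{Proofs of applications}\label{s.app}

In this section we assume Theorems~\ref{t.main} and~\ref{t.crit}, and write $\delta=2^{-j}$. Since $\|\rho_j\|_2$ increases with $j$, it suffices to bound it for $j\ge2$.

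\begin{proof}[Proof of Corollary~\ref{c.inc}]
Let $A$ be the closed set of paths with a point of increase, and fix a small $\eta>0$. Take $x$ uniform in $[-\frac12,\frac12]$ and independent three-dimensional Bessel processes $R,R'$ of rate two, started from zero. Define $\varphi\in\cC$ by $\varphi(x)-\varphi(x-s)=R(s)$ and $\varphi(x+s)-\varphi(x)=R'(s)$. Let $\mu$ be the law of $\varphi$ restricted to the event that $R$ and $R'$ are $(\frac12-\eta)$-H\"older on $[0,2]$ with constant $M$. For a large fixed $M\ge1$, this is a nonzero measure on $A$.

Put $w=M\delta^{1/2-\eta}$. Let $E_i$ be the event that $\varphi\le\varphi(i\delta)+w$ at the grid points in $[-1,i\delta]$ and $\varphi\ge\varphi(i\delta)-w$ at the grid points in $[i\delta,1]$. Suppose that $x=i\delta+a$ with $0<a<\delta$. Then $E_i$ holds on the H\"older event.

Write $k_s$ for the centred Gaussian density of variance $2s$. The density of $R(a)$ at $r$ is $r^2k_a(r)/a$, and the transition density of $R$ from $r$ to $r'$ in time $\delta$ is at most $(r'/r)k_\delta(r'-r)$. The ratios telescope. Hence the joint density of $R(a),R(a+\delta),\dots,R(1+x)$ is at most $R(a)R(1+x)/a$ times the corresponding Brownian density, and this factor is at most $Ca^{-1/2-\eta}$ on the H\"older event. The same holds for $R'$, with $\delta-a$ in place of $a$. Since $k_a*k_{\delta-a}=k_\delta$,
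\[
\rho_j\le C\sum_i\one_{E_i}\int_0^\delta\big(a(\delta-a)\big)^{-1/2-\eta}\,da\le C\delta^{-2\eta}\sum_i\one_{E_i},
\]
where the sum is over $i\delta\in[-\frac12,\frac12)$.

A Brownian motion from zero, observed at multiples of $\delta$, stays above $-w$ for a duration $r$ with probability at most $Cwr^{-1/2}$, because $w\ge\delta^{1/2}$. Apply this to the left of $i\delta$, to the right of $i'\delta$, and to the two halves of the interval between them. The result is
\[
\nu(E_i\cap E_{i'})\le Cw^4\delta^{-1}(1+|i-i'|)^{-1}.
\]
Thus $\|\rho_j\|_2^2\le C\delta^{-8\eta}\log\delta^{-1}$. Theorem~\ref{t.crit} applies for every $\gamma>0$, so $\dk(A)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.sharp}]
Let $\beta=4(1-d)$. Choose a compact Ahlfors regular set $E\subset\R^4$ of dimension $4-\beta$, with natural measure $m$. Let $\Phi(\varphi)$ be the vector of values of $\varphi\in\cC$ at $\pm\frac13$ and $\pm\frac23$, and set $A=\Phi^{-1}(E)$.

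The probability that $\Phi$ lies within $r$ of $E$ is $O(r^\beta)$. The variable $h_t(x)-h_0(x)$ has the law of $t^{1/3}(h_1(0)-h_0(0))$, which has all moments by \eqref{e.shape} below. So $t\mapsto\Phi(h_t)$ is locally H\"older of every order below $1/3$. The analogous order for $Z$ is $1/4$. Counting the dyadic time intervals at whose left endpoint $\Phi$ is close to $E$ gives
\[
\dk(A)\le1-\beta/3,\qquad\de(A)\le1-\beta/4,
\]
with $\cT(h,A)$ empty if $\beta>3$.

For the lower bounds, take $\mu=\int\nu(\,\cdot\mid\Phi=z)\,m(dz)$. Each of the four points is at distance $\delta/3$ from the grid, and they lie in different cells. Given the grid values, the coordinates of $\Phi$ are therefore independent Gaussians with variance of order $\delta$. By Bayes' rule, $\rho_j$ is the $m$-integral of the ratio of this conditional density to the unconditional one. Hence $\rho_j\le C\delta^{-2}\delta^{(4-\beta)/2}$, and $\|\rho_j\|_2^2\le\|\rho_j\|_1\|\rho_j\|_\infty\le C\delta^{-\beta/2}$. Apply Theorem~\ref{t.crit} with $\gamma=\beta/2$.
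\end{proof}

\section{Notation and setup}\label{s.setup}

Throughout, $\eta>0$ is small and $N$ is large. Both are arbitrary, and we adjust them between lines without comment. Unless we say otherwise, the constant implied by $\lesssim$ depends only on such exponents. Probability spaces are complete.

\subsection{Inputs concerning the directed landscape}
We use the following published results.

\begin{enumerate}
\item[(L1)] \cite{DOV} The landscape is continuous, satisfies the metric composition law, and has independent increments in time. Its law is invariant under translations, under $1{:}2{:}3$ scaling, and under the flip that reverses space and time. The processes $\cL(\cdot,0;0,1)$ and $\cL(0,0;\cdot,1)$ are parabolic Airy$_2$ processes, whose law is symmetric under $x\mapsto-x$. For $x\le x'$, the function $y\mapsto\cL(x',0;y,t)-\cL(x,0;y,t)$ is nondecreasing.

\item[(L2)] By \cite[Corollary 10.7]{DOV}, there is a random $\mathfrak c$ with all moments finite such that, for all $x,y$ and $s<t$,
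\begin{equation}\label{e.shape}
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\mathfrak c\,(1+|x|+|y|+|s|+|t|)^{1/2}.
\end{equation}
The left side also tends to zero locally uniformly as $t-s\to0$. So $h^f_t(y)$ is continuous for $t>0$, and up to $t=0$ when $f$ is continuous.

\item[(L3)] \cite[Theorem 4.5]{MQR} Modulo additive constants, $h$ is a stationary Markov process with marginal $\nu$.

\item[(L4)] On a compact interval, the increments of the parabolic Airy$_2$ process have a density with respect to $\nu$ that lies in $L^q$ for every finite $q$ \cite[Theorem 1.1]{CHH}. For admissible $f$ and $t>0$, the increments of $h^f_t$ on a compact interval are absolutely continuous with respect to $\nu$ \cite[Theorem 1.2]{SV}.

\item[(L5)] By \cite[Theorem 5.1]{BSS} and flip symmetry, there is a random function $\mathfrak B$, determined by $\cL$, with the following almost sure property. If $s_n\to-\infty$ and $x_n/s_n\to0$, then for every compact subset of $\R^2$ and all large $n$,
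\[
\cL(x_n,s_n;p)-\cL(x_n,s_n;q)=\mathfrak B(p,q)\quad\text{for all $p,q$ in that set.}
\]
\end{enumerate}

Let $P_t$ be the semigroup of $h$ on $L^2(\nu)$ and $\cG$ its generator, so that $\DK(t;g)=\ip g{g-P_tg}$. For $g$ in the domain of $\cG$,
\begin{equation}\label{e.mart}
\E\Big[\Big(g(h_t)-g(h_0)-\int_0^t\cG g(h_r)\,dr\Big)^2\Big]=-2t\ip g{\cG g}.
\end{equation}
Indeed, the expression being squared is a martingale with stationary increments. Its variance is thus linear in $t$, and the slope is found by letting $t\to0$.

\subsection{Localisation}
Let $\cF_L$ be the $\sigma$-algebra of increments in $[-L,L]$, and set
\[
\loc_L(g)=\|g-\E_\nu[g\mid\cF_L]\|_2 .
\]

\begin{lemma}\label{l.loc}
Suppose that $f(x)-f(y)\le M(1+|x|)$ for all $x\in\R$ and $|y|\le3$, where $M\ge1$. For $|y|\le3$, every maximiser $x$ in \eqref{e.var} satisfies $|x-y|\le\max\{1,6t(M+\mathfrak c)\}$.
\end{lemma}

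\begin{proof}
Suppose that $r=|x-y|\ge\max\{1,t\}$. Comparing the starting points $x$ and $y$ and using \eqref{e.shape} gives $r^2/t\le M(4+r)+2\mathfrak c(7+r+t)^{1/2}\le6r(M+\mathfrak c)$.
\end{proof}

For Brownian $f$, the least such $M$ has all moments. Let $h_0'$ be obtained from $h_0$ by resampling the increments outside $[-L,L]$, and evolve both profiles in the same landscape. Lemma~\ref{l.loc} shows that
\begin{equation}\label{e.couple}
\P\big(h_r=h'_r\text{ on }[-3,3]\text{ for all }r\le L^{1/2}\big)\ge1-O(L^{-N}).
\end{equation}
We will combine this with the inequality $\loc_L(g)\le\|g(h_0)-g(h_0')\|_2$.

\subsection{Gaussian preliminaries}
For a profile $\varphi$ with law $\nu$, the formula $u(e)=2^{-1/2}\int e\,d\varphi$ defines a standard white noise on $\R$. We write $u_t$ for the white noise of $h_t$. Let $I_n$ denote the $n$-fold Wiener integral. For a contraction $q$ of $L^2(\R)$, its second quantisation $\Gamma(q)$ maps $I_n(v)$ to $I_n(q^{\otimes n}v)$. It is a Markov operator that preserves $\nu$; see \cite{Jan} for this, for Mehler's formula, and for hypercontractivity. The semigroup of $Z$ is $Q_s=\Gamma(e^{s\Delta})$.

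Given a grid $a+\delta\Z$, let $\pi$ be the orthogonal projection onto functions that are constant on its cells. Then $\Pi=\Gamma(\pi)$ is conditional expectation given the increments between grid points. For the grid $2^{-j}\Z$ we write $\pi_j$ and $\Pi_j$.

\begin{lemma}\label{l.grid}
Let $\Pi$ and $\Pi'$ correspond to the grids $\delta\Z$ and $\delta/2+\delta\Z$. For $g\in L^2(\nu)$,
\[
\|g-\Pi g\|_2^2\lesssim\DE(\delta^2;g)\lesssim\|g-\Pi g\|_2^2+\|g-\Pi'g\|_2^2 .
\]
If $g$ is $\cF_1$-measurable and $s\le1$, then $s\Var(g)\lesssim\DE(s;g)$.
\end{lemma}

\begin{proof}
For self-adjoint operators $0\le q,q'\le1$ and $C\ge1$, we claim that
\begin{equation}\label{e.lift}
1-q'\le C(1-q)\quad\Longrightarrow\quad1-\Gamma(q')\le C(1-\Gamma(q)).
\end{equation}
Indeed, $q''=1-(1-q')/C$ dominates $q$, so $\Gamma(q'')\ge\Gamma(q)$. For $a_i\in[0,1]$, the function $\theta\mapsto1-\prod_i(1-\theta a_i)$ is concave on $[0,1]$. The spectral theorem therefore gives $1-\Gamma(q')\le C(1-\Gamma(q''))$.

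For $v\in L^2(\R)$ we have $\ip v{(1-e^{\delta^2\Delta})v}=\frac12\E\|v-v(\cdot+Y)\|^2$, where $Y$ is centred Gaussian with variance $2\delta^2$. Also
\[
\|v-\pi v\|^2\le(2\delta)^{-1}\int_{-\delta}^\delta\|v-v(\cdot+y)\|^2\,dy .
\]
So $1-\pi\lesssim1-e^{\delta^2\Delta}$, and \eqref{e.lift} gives the first inequality.

Next let $\bar v=\pi v$, with value $\bar v_i$ on cell $i$, and put $S=\delta\sum_i(\bar v_{i+1}-\bar v_i)^2$. Then $\|\bar v-\pi'\bar v\|^2=S/4$ and $\|\bar v-\bar v(\cdot+y)\|^2\le\lceil|y|/\delta\rceil^2S$. It follows that
\[
\ip v{(1-e^{\delta^2\Delta})v}\lesssim\|v-\bar v\|^2+\|\bar v-\pi'\bar v\|^2=\ip v{(1-\pi\pi'\pi)v}.
\]
By \eqref{e.lift}, $\DE(\delta^2;g)\lesssim\|g-\Pi g\|_2^2+\|(1-\Pi')\Pi g\|_2^2$, which gives the second inequality.

Finally, a function supported in $[-1,1]$ has at most half of its squared Fourier mass in a fixed small neighbourhood of zero. Hence $\one_{[-1,1]}e^{s\Delta}\one_{[-1,1]}$ has norm at most $1-cs$, and the last claim follows chaos by chaos.
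\end{proof}

\section{The lower comparison: hidden cells}\label{s.lower}

\begin{proposition}\label{p.erase}
Let $\Pi$ correspond to a grid of spacing $\delta\le1$, and let $t\ge\delta^{3/2-\eta}$. For every $g\in L^3(\nu)$,
\[
\|g-\Pi g\|_2\lesssim\DK(t;g)^{1/2}+\loc_{1/\delta}(g)+\delta^N\|g\|_3 .
\]
\end{proposition}

With Lemma~\ref{l.grid}, this gives
\begin{equation}\label{e.lowergen}
\DE(\delta^2;g)\lesssim\DK(\delta^{3/2-\eta};g)+\loc_{1/\delta}(g)^2+\delta^N\|g\|_3^2,
\end{equation}
and \eqref{e.lower} follows.

\begin{proof}
We may assume that $\delta$ is small. Since $\DK(t;\cdot)^{1/2}$ is a seminorm bounded by $\sqrt2\|\cdot\|_2$, we may also assume that $g$ is $\cF_{1/\delta}$-measurable. Let $I$ be the set of cells that meet $[-1/\delta,1/\delta]$.

Write $h_0$ as its linear interpolation $\zeta$ between grid points, plus independent Brownian bridges $b_i$ on the cells. Set $w=\delta^{1/2-\eta/10}$, and let $\mathsf{Small}$ be the event that $\sup|b_i|\le w$ for all $i\in I$. This event has probability $1-O(\delta^N)$. Let $H(y)$ be the supremum in \eqref{e.var} restricted to grid points $x$. Call a cell \emph{hidden} if
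\[
\zeta(x)+w+\cL(x,0;y,t)\le H(y)\quad\text{for all $x$ in the cell and all $y\in\R$.}
\]
The set of hidden cells depends only on $(\zeta,\cL)$. On $\mathsf{Small}$, the whole profile $h_t$ can be computed without knowing the bridges in the hidden cells of $I$.

\smallskip\noindent\emph{Step 1: regular grid data.}
Let $r_0$ be the least multiple of $\delta$ with $r_0\ge9w^2$, and put $r_k=4^kr_0$. Let $m$ be maximal with $r_m\le\delta^{1-2\eta/3}$. Then $r_m\le t^{2/3}$ and $m\ge c\eta\log\delta^{-1}$. Call $\zeta$ \emph{regular} if every cell $[a,a+\delta]$ in $I$ satisfies $|\zeta(a+\delta)-\zeta(a)|\le w$ and, for each sign,
\begin{equation}\label{e.regular}
|\zeta(a\pm r_k)-\zeta(a)|\le\Lambda r_k^{1/2}\quad\text{for at least $m/2$ indices $k\in\{0,\dots,m-1\}$.}
\end{equation}
The Gaussian vector with entries $r_k^{-1/2}(\zeta(a\pm r_k)-\zeta(a))$ has covariance $2\cdot2^{-|k-k'|}$, of operator norm at most $6$. If \eqref{e.regular} fails, its squared length exceeds $\Lambda^2m/2$, which has probability at most $2^{m/2}e^{-\Lambda^2m/48}$. We fix $\Lambda=\Lambda(\eta,N)$ so that $\zeta$ is regular with probability $1-O(\delta^N)$.

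\smallskip\noindent\emph{Step 2: given regular $\zeta$, each cell of $I$ is hidden with probability at least $1/2$.}
Translate the cell to $[0,\delta]$, and let $\cW(x)=\cL(x,0;0,t)-\cL(0,0;0,t)$. Consider the event that $\sup_{[0,\delta]}\cW\le w$ and that, for each sign, one of the indices in \eqref{e.regular} satisfies $\cW(\pm r_k)\ge(\Lambda+1)r_k^{1/2}$.

Suppose first that $\cW$ is replaced by Brownian motion. The number of successful indices then has mean at least $c(\Lambda)m$. Its variance is $O(m)$, since the underlying Gaussians have correlations $2^{-|k-k'|}$. So the event fails with probability tending to zero as $\delta\to0$, uniformly over regular $\zeta$. Now $\cW$ on $[-t^{2/3},t^{2/3}]$ is a Brownian rescaling of the increments of the parabolic Airy$_2$ process on $[-1,1]$. By (L4), the event has probability at least $1/2$ for $\cW$ itself when $\delta$ is small.

On the event, there are grid points $x_-\le0$ and $x_+\ge\delta$ such that, for every $x\in[0,\delta]$,
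\[
\zeta(x_\pm)+\cW(x_\pm)\ge\zeta(0)+3w\ge\zeta(x)+w+\cW(x).
\]
This says that $\zeta(x_\pm)+\cL(x_\pm,0;y,t)\ge\zeta(x)+w+\cL(x,0;y,t)$ at $y=0$. By the monotonicity in (L1), the inequality for $x_+$ persists for all $y\ge0$, and that for $x_-$ persists for all $y\le0$. So the cell is hidden.

\smallskip\noindent\emph{Step 3: orthogonal decomposition.}
Condition on a regular $\zeta$, on $\mathsf{Small}$, and on the bridges outside $I$. The bridges $(b_i)_{i\in I}$ remain independent of each other and of $\cL$. Let $g=\sum_{S\subseteq I}g_S$ be the Hoeffding decomposition of $g$ for their conditional product law. For fixed $\cL$, the variable $g(h_t)$ is a function of the bridges in cells that are not hidden. Its squared distance from $g(h_0)$ is therefore at least
\[
\sum_S\|g_S\|_2^2\,\one\{S\text{ contains a hidden cell}\}.
\]
By Step 2, each nonempty $S$ contains a hidden cell with probability at least $1/2$. The average of the last display over $\cL$ is thus at least half the conditional variance of $g$. With $\bar g(\zeta)=\E[g(h_0)\mid\zeta,\mathsf{Small}]$, we obtain
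\[
\E\big[(g(h_0)-\bar g(\zeta))^2;\ \zeta\text{ regular},\ \mathsf{Small}\big]\le4\DK(t;g).
\]
The complementary event contributes $O(\delta^N)\|g\|_3^2$, by H\"older's inequality. Since $\|g-\Pi g\|_2\le\|g-\bar g\|_2$, the proof is complete.
\end{proof}

\section{The upper comparison}\label{s.upper}

\subsection{Time integrals}
For $W\in L^2(\nu)$, write $[W]_t=\big\|\int_0^tW(h_r)\,dr\big\|_2$. Clearly $[W]_t\le t\|W\|_2$. Proposition~\ref{p.erase} improves this when $W$ depends on the fine structure of the profile.

\begin{lemma}\label{l.kv}
Let $W\in L^3(\nu)$ be $\cF_3$-measurable with $\Pi_jW=0$, where $j\ge0$. For $t\le1$,
\[
[W]_t\lesssim t^{1/2}\big(2^{-(3/4-\eta)j}\|W\|_2+2^{-Nj}\|W\|_3\big).
\]
\end{lemma}

\begin{proof}
Let $g=\int_0^\infty e^{-r/t}P_rW\,dr$, so that $W=g/t-\cG g$ and $\|\cG g\|_2\le2\|W\|_2$. Put
\[
a=\ip gW=\|g\|_2^2/t-\ip g{\cG g},
\]
a sum of two nonnegative terms. By \eqref{e.mart},
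\[
[W]_t\le3\|g\|_2+(2ta)^{1/2}\le5(ta)^{1/2},\qquad (2\DK(\tau;g))^{1/2}\le(2\tau a)^{1/2}+2\tau\|W\|_2 .
\]
By \eqref{e.couple} and H\"older's inequality, $\loc_L(P_rW)\lesssim L^{-N}\|W\|_3$ for $r\le L^{1/2}$. Hence $\loc_L(g)\lesssim L^{-N}\|W\|_3$. Apply Proposition~\ref{p.erase} at time $\tau=2^{-(3/2-2\eta)j}$ to get
\[
a=\ip{g-\Pi_jg}W\lesssim\|W\|_2\big((\tau a)^{1/2}+\tau\|W\|_2+2^{-2Nj}\|W\|_3\big).
\]
So $a\lesssim\tau\|W\|_2^2+2^{-2Nj}\|W\|_3^2$, as required.
\end{proof}

Suppose that $W_j$, $j\ge j_0$, are $\cF_3$-measurable and that $\Pi_j(W_{j+1}-W_j)=0$. Summing the lemma gives, for $t\le1$,
\begin{equation}\label{e.multi}
\sup_{j\ge j_0}[W_j]_t\lesssim t\|W_{j_0}\|_2+t^{1/2}\sum_{j\ge j_0}\big(2^{-(3/4-\eta)j}\|W_j\|_2+2^{-Nj}\|W_j\|_3\big).
\end{equation}
When $W_j=\Pi_jW$, the right side also bounds $[W]_t$.

\subsection{Linear observables}
A \emph{test function} is a Lipschitz function $e:\R\to\R$, supported in $J=[-2,2]$, whose derivative has bounded variation. The next lemma comes from the known relation between the two-point function and the maximiser \cite{Pim}.

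\begin{lemma}\label{l.two}
For a test function $e$, we have $\|u_t(e)-u_0(e)\|_2\lesssim t^{2/3}\|e'\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $y+X_t$ be the rightmost maximiser in the definition of $h_t(y)$. The law of $X_t$ does not depend on $y$ and equals that of $t^{2/3}X_1$, which has all moments. Let $\bar e(x)=\int_0^xe$. Adding $\theta\sqrt2\,\bar e$ to $h_0$ changes $h_t(y)$ by at least $\theta\sqrt2\,\bar e(y+X_t)$, for either sign of $\theta$. By the Cameron--Martin formula, $\E h_t(y)$ is differentiable in $\theta$ with derivative $\E[h_t(y)u_0(e)]$ at zero. This derivative must therefore equal $\sqrt2\,\E\bar e(y+X_t)$. Integrating against $-2^{-1/2}e'(y)$ gives $\E[u_t(e)u_0(e)]=\E\ip e{e(\cdot+X_t)}$. Thus
\[
\|u_t(e)-u_0(e)\|_2^2=\E\|e-e(\cdot+X_t)\|_{L^2}^2\le\|e'\|_{L^2}^2\,\E X_t^2.\qedhere
\]
\end{proof}

We next identify the evolution of $u_t(e)$ with that given by the Burgers equation; compare \cite{GGP}. We identify a Hilbert--Schmidt operator with its kernel.

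\begin{lemma}\label{l.burgers}
There is a constant $\lambda\ne0$ with the following property. Let $e$ be a test function. Let $T_n$ be symmetric Hilbert--Schmidt operators on $L^2([-3,3])$, bounded in operator norm, that converge weakly to multiplication by $e'$. Then
\[
\lim_{n\to\infty}\ \sup_{0<t\le1}t^{-1/2}\Big\|u_t(e)-u_0(e)-\lambda\int_0^tI_2(T_n)(h_r)\,dr\Big\|_2=0 .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $e$. Let $F=u(e)$, $F_\tau=\tau^{-1}\int_0^\tau P_rF\,dr$, and $Y_\tau=\cG F_\tau=(P_\tau F-F)/\tau$. By Lemma~\ref{l.two},
\[
-\ip{F_\tau}{\cG F_\tau}=\tau^{-1}\big(\DK(\tau;F)+\ip{F_\tau-F}{F-P_\tau F}\big)\lesssim\tau^{1/3}.
\]
So \eqref{e.mart} shows that $u_t(e)-u_0(e)$ is the $L^2$ limit of $\int_0^tY_\tau(h_r)\,dr$ as $\tau\to0$. Write $[W]_*=\sup_{t\le1}t^{-1/2}[W]_t$. It suffices to prove that $[Y_\tau-\lambda I_2(T_n)]_*\to0$ as $\tau\to0$ and $n\to\infty$ jointly.

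Let $\Psi(h_0)=\E[h_1(0)-h_0(0)\mid h_0]$ and $\eps=\tau^{2/3}$. By scaling and translation invariance,
\[
Y_\tau(\varphi)=-2^{-1/2}\eps^{-1}\int e'(x)\,\Psi\big(\eps^{-1/2}\varphi(x+\eps\,\cdot)\big)\,dx .
\]
The function $\Psi$ has all moments, and $\loc_R(\Psi)\lesssim R^{-N}$ by \eqref{e.couple}. Its first two chaos kernels $v_1,v_2$ therefore satisfy $\int(1+|a|)|v_1(a)|\,da+\iint|v_2|<\infty$. Reflection symmetry makes $v_1$ odd.

Replace $\Psi$ by $\E_\nu[\Psi\mid\cF_R]$ with $R=\eps^{-1/20}$. This changes $Y_\tau$ by $o(1)$ in $L^2$ and makes it $\cF_3$-measurable. The constant term does not contribute, because $\int e'=0$. Let $Y^{(1)}$, $Y^{(2)}$ and $Y^{(\ge3)}$ be the remaining chaos components. We apply \eqref{e.multi} to each. In the first two chaoses, the $L^3$ and $L^2$ norms are comparable.

\smallskip\noindent\emph{First chaos.}
We have $Y^{(1)}=u(k_\eps)$, where $k_\eps(z)=-(2\eps)^{-1/2}\int_{-R}^Rv_1(a)e'(z-\eps a)\,da$. Since $v_1$ is odd and $e'$ has bounded variation, $\|k_\eps\|_{L^1}\lesssim\eps^{1/2}$. Hence $\|\Pi_jY^{(1)}\|_2\lesssim2^{j/2}\eps^{1/2}$, and \eqref{e.multi} with $j_0=0$ gives $[Y^{(1)}]_*\to0$.

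\smallskip\noindent\emph{Second chaos.}
We have $Y^{(2)}=I_2(S_\eps)$, where
\[
\ip{k}{S_\eps \tilde k}=-2^{-1/2}\iint_{[-R,R]^2}v_2(a,b)\int e'(x)\,k(x+\eps a)\,\tilde k(x+\eps b)\,dx\,da\,db .
\]
These operators are bounded in norm and converge weakly to multiplication by $\lambda e'$, where $\lambda=-2^{-1/2}\iint v_2$. So $T=S_\eps-\lambda T_n$ is bounded and tends weakly to zero. Now $\Pi_jI_2(T)=I_2(\pi_jT\pi_j)$, and $\pi_j$ has rank $6\cdot2^j$ on $L^2([-3,3])$. Thus $\|\Pi_jI_2(T)\|_2\lesssim2^{j/2}$, and this norm tends to zero for each fixed $j$. Dominated convergence in \eqref{e.multi} gives $[I_2(T)]_*\to0$.

\smallskip\noindent\emph{Higher chaoses.}
Let $\one_x$ be the indicator of $[x-\eps R,x+\eps R]$. Since the chaos kernels at $x$ are supported in powers of this interval,
\[
\|\Pi_jY^{(\ge3)}\|_2^2\lesssim\eps^{-2}\iint_{J^2}\|\one_x\pi_j\one_y\|_{\mathrm{op}}^3\,dx\,dy .
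\]
The operator norm is at most $\min\{1,2\eps R2^j\}\lesssim(\eps R2^j)^{1/4}$. It is also at most the Hilbert--Schmidt norm, whose square has integral $O((\eps R)^22^j)$ over $J^2$. Therefore
\[
\|\Pi_jY^{(\ge3)}\|_2\lesssim R^{9/8}\eps^{1/8}2^{5j/8}\le\eps^{1/16}2^{5j/8},\qquad\|\Pi_jY^{(\ge3)}\|_3\lesssim\eps^{-1}.
\]
Taking $2^{j_0}$ of order $\eps^{-1/20}$ in \eqref{e.multi} gives $[Y^{(\ge3)}]_*\to0$.

\smallskip
Finally, if $\lambda$ were zero, then $\DK(t;u(e))$ would vanish for all $t\le1$ and all $e$, contradicting \eqref{e.lower}.
\end{proof}

\subsection{Reduction to finitely many modes}
Let $V$ be a finite-dimensional space of test functions, with orthonormal basis $(e_n)$, and put $\xi_n=u(e_n)$. Let $F=\phi(\xi)$, where $\phi$ is $C^2$ with bounded first and second derivatives. Define
\[
u_V=\sum_n\xi_ne_n,\qquad\psi=\sum_n\partial_n\phi(\xi)\,e_n',\qquad c_{abn}=\int e_ae_be_n',
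\]
and the truncated Burgers operator
\[
\cA_VF=\int\psi\,(u_V^2-\E u_V^2)\,dx=\sum_{a,b,n}c_{abn}(\xi_a\xi_b-\delta_{ab})\,\partial_n\phi(\xi).
\]
Let $p_j$ be the orthogonal projection of $L^2(J)$ onto $V+\pi_jL^2(J)$, with kernel $p_j(x,y)$.

\begin{proposition}\label{p.galerkin}
For $t\le1$ and $q\in\{2,3\}$, set
\[
B_q=\sup_{j:\,2^j\ge t^{-2/3}}2^{-j/2}\Big\|\Big(\int\psi(x)^2\big(p_j(x,x)+u_V(x)^2\big)\,dx\Big)^{1/2}\Big\|_q .
\]
Then, with a constant that does not depend on $V$ or $F$,
\[
\Big\|F(h_t)-F(h_0)-\lambda\int_0^t\cA_VF(h_r)\,dr\Big\|_2\lesssim t^{2/3-\eta}B_2+t^NB_3 .
\]
\end{proposition}

\begin{proof}
Let $b^j$ be the vector with entries $I_2(p_je_n'p_j)$, and put
\[
W_j=\nabla\phi(\xi)\cdot b^j=\int\psi\,\big((p_ju)^2-\E(p_ju)^2\big)\,dx .
\]
We first prove the chain rule
\begin{equation}\label{e.chain}
F(h_t)-F(h_0)=\lim_{j\to\infty}\lambda\int_0^tW_j(h_r)\,dr\quad\text{in }L^1,
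\end{equation}
by the usual construction of the Young integral. Write $\xi(r)=\xi(h_r)$ and $M_r=\xi(r)-\xi(0)-\lambda\int_0^rb^j(h_s)\,ds$. By Lemma~\ref{l.burgers} and stationarity, $\|M_r-M_{r'}\|_2\le\eps_j|r-r'|^{1/2}$ with $\eps_j\to0$. Let
\[
S_k=\sum_{0\le i<2^k}\nabla\phi(\xi(t_i))\cdot(M_{t_{i+1}}-M_{t_i}),\qquad t_i=it2^{-k}.
\]
Then $\|S_0\|_1\le C_F\eps_j$, and Lemma~\ref{l.two} gives $\|S_{k+1}-S_k\|_1\le C_F\eps_j2^k2^{-2k/3}2^{-k/2}$, which is summable in $k$. By Taylor's formula and Lemma~\ref{l.two} again, $S_k$ converges in $L^1$ to $F(h_t)-F(h_0)-\lambda\int_0^tW_j(h_r)\,dr$. This proves \eqref{e.chain}.

Now let $R_j=W_j-\cA_VF$. The field $\tilde u=p_ju-u_V$ is independent of $\xi$, and
\[
R_j=2\int\psi\,u_V\tilde u\,dx+\int\psi\,(\tilde u^2-\E\tilde u^2)\,dx .
\]
Consequently
\[
\E[R_j^2\mid\xi]\le4\int\psi^2u_V^2\,dx+2\|\psi p_j\|_{\mathrm{HS}}^2\le4\int\psi^2\big(u_V^2+p_j(x,x)\big)\,dx .
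\]
By hypercontractivity, applied conditionally on $\xi$, we get $\|R_j\|_q\lesssim2^{j/2}B_q$ whenever $2^j\ge t^{-2/3}$. The difference $R_{j+1}-R_j$ has conditional mean zero given $p_ju$, so it is annihilated by $\Pi_j$. Apply \eqref{e.multi} to $(R_j)$, with $j_0$ minimal such that $2^{j_0}\ge t^{-2/3}$. This gives $\sup_{j\ge j_0}[R_j]_t\lesssim t^{2/3-\eta}B_2+t^NB_3$. Conclude by \eqref{e.chain} and Fatou's lemma.
\end{proof}

\subsection{The Gaussian estimate}
We now choose the modes. Let $\kappa_n=n\pi/4$ and $e_n(x)=2^{-1/2}\sin(\kappa_n(x+2))\one_J(x)$, and let $V$ be the span of $e_1,\dots,e_K$.

\begin{lemma}\label{l.stream}
Let $\phi$ be smooth with bounded derivatives. Put $v=(n\,\partial_n\phi(\xi))_{n\le K}$ and $\mathsf H=(an\,\partial_a\partial_n\phi(\xi))_{a,n\le K}$, and let $|\cdot|$ denote the Euclidean norm of the entries. Then
\[
\|\cA_VF\|_2^2\lesssim K^\eta\big(K^{4/3}\,\E|v|^2+K^{-2/3}\,\E|\mathsf H|^2\big)+K^{-N}\big\||v|+|\mathsf H|\big\|_4^2 .
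\]
\end{lemma}

\begin{proof}
The coefficient $c_{abn}$ is a constant multiple of $n(\one\{n=|a-b|\}-\one\{n=a+b\})$. It is symmetric in $a,b$, and $c_{abn}+c_{bna}+c_{nab}=\int(e_ae_be_n)'=0$. If two of the indices are fixed, it is nonzero for at most two values of the third. Let $k=K^{2/3}$, and split $\cA_V=\cA^{\mathrm{lo}}+\cA^{\mathrm{hi}}$ according to whether or not $\max\{a,b,n\}\le k$.

We have $\cA^{\mathrm{lo}}F=z\cdot v$, where $z_n=n^{-1}\sum_{a,b\le k}c_{abn}(\xi_a\xi_b-\delta_{ab})$ for $n\le k$, and $z_n=0$ otherwise. Since $\E z_n^2\lesssim k$, hypercontractivity gives $|z|^2\le K^\eta k^2$ outside an event of probability $O(K^{-N})$.

For the other part, define
\[
q^a_{bn}=\frac{2\,(b\,c_{abn}-n\,c_{anb})}{a+b+n}\,\one\{\max\{a,b,n\}>k\},\qquad X_b=\sum_{a,n}q^a_{bn}\,\xi_a\,\partial_n\phi .
\]
The array $q^a_{bn}$ is antisymmetric in $b,n$. By the cyclic identity, $q^a_{bn}+q^b_{an}=2c_{abn}$ when $\max\{a,b,n\}>k$. These two facts give
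\[
\cA^{\mathrm{hi}}F=\sum_b(\xi_b-\partial_b)X_b,
\]
because antisymmetry removes the second derivatives of $\phi$. Gaussian integration by parts, followed by the Cauchy--Schwarz inequality with weights $a/b$ and $b/a$, yields
\begin{equation}\label{e.skor}
\|\cA^{\mathrm{hi}}F\|_2^2=\E|X|^2+\E\sum_{a,b}\partial_aX_b\,\partial_bX_a\le\E|X|^2+\E\sum_{a,b}\Big(\frac ab\,\partial_aX_b\Big)^2 .
\end{equation}

Let $M^a_{bn}=q^a_{bn}/(bn)$, so that $|M^a_{bn}|\lesssim(a+b+n)^{-1}$. Put $M=\sum_a\xi_aM^a$ and $\widetilde M_{bn}=bM_{bn}$. Then
\[
X=\widetilde Mv,\qquad\frac ab\,\partial_aX_b=a(M^av)_b+(M\,a\partial_av)_b .
\]
Each $M^a$ has at most two nonzero entries in each row and column. So $\sum_{a,b}a^2(M^av)_b^2\lesssim K|v|^2$, and \eqref{e.skor} is at most a constant times
\[
\E\big[(K+\|\widetilde M\|_{\mathrm{op}}^2)|v|^2+\|M\|_{\mathrm{op}}^2|\mathsf H|^2\big].
\]

The matrix Gaussian series inequality \cite[Theorem 1.5]{Tro} states that, for $K\times K$ matrices $M^a$,
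\[
\P(\|M\|_{\mathrm{op}}\ge x)\le2Ke^{-x^2/(2\sigma^2)},\qquad\sigma^2=\max\Big\{\Big\|\sum_aM^a(M^a)^{\mathsf T}\Big\|_{\mathrm{op}},\Big\|\sum_a(M^a)^{\mathsf T}M^a\Big\|_{\mathrm{op}}\Big\}.
\]
By sparsity, $\sigma^2$ is at most twice the largest row or column sum of the array $\sum_a(M^a_{bn})^2$. Thus $\sigma^2\lesssim\sum_{b\ge1}\max\{b,k\}^{-2}\lesssim1/k$. For $\widetilde M$ the coefficients are bounded, and $\sigma^2\lesssim K$. Outside an event of probability $O(K^{-N})$, we therefore have $\|M\|_{\mathrm{op}}^2\le K^\eta/k$ and $\|\widetilde M\|_{\mathrm{op}}^2\le K^{1+\eta}$.

Combining the bounds gives the main term. All moments of $|z|$, $\|M\|_{\mathrm{op}}$ and $\|\widetilde M\|_{\mathrm{op}}$ are polynomial in $K$, so H\"older's inequality bounds the contribution of the exceptional events by the last term.
\end{proof}

\subsection{Completing the upper comparison}
We prove a statement for observables that need not be local. Let $\chi$ equal $1$ on $[-1,1]$, equal $\cos(\pi(|x|-1)/2)$ for $1\le|x|\le2$, and vanish elsewhere. By Mehler's formula, $\Gamma(\chi)g$ is the average of $g$ when $u$ is replaced by $\chi u+(1-\chi^2)^{1/2}u'$, with $u'$ an independent white noise. This operation does not alter the increments in $[-1,1]$.

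\begin{proposition}\label{p.upper}
Let $t\le1$ and $s=t^{6/5-\eta}$. For every $g\in L^4(\nu)$,
\[
\DK(t;\Gamma(\chi)g)\lesssim\DE(s;g)+s\|g\|_2^2+t^N\|g\|_4^2 .
\]
\end{proposition}

If $g$ is $\cF_1$-measurable, then $\Gamma(\chi)g=g$. Subtracting the mean and using the last part of Lemma~\ref{l.grid}, we obtain \eqref{e.upper}.

\begin{proof}
We may assume that $t$ is small, that $\eta\le1/20$, and, by density, that $g$ is bounded. Write $\mathsf D=\DE(s;g)+s\|g\|_2^2$. The Dirichlet form of $Q_s$ is
\[
\cE\Big(\sum_nI_n(v_n)\Big)=\sum_nn!\,\|\nabla v_n\|_{L^2}^2 .
\]

\smallskip\noindent\emph{Step 1: smoothing.}
By the spectral theorem, $\|g-Q_sg\|_2^2$ and $s\cE(Q_sg)$ are both at most $\DE(s;g)$. The operator $\Gamma(\chi)$ multiplies the $n$th kernel by $\chi^{\otimes n}$. Since $(\chi')^2\lesssim1-\chi^2$,
\[
|\nabla\chi^{\otimes n}|^2\lesssim\sum_i\big(1-\chi(x_i)^2\big)\prod_{l\ne i}\chi(x_l)^2\le1 .
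\]
So $G=\Gamma(\chi)Q_sg$ satisfies $\|\Gamma(\chi)g-G\|_2^2+s\cE(G)\lesssim\mathsf D$, and its kernels lie in $H^1_0(J^n)$.

Expand $G=\sum_\alpha G_\alpha H_\alpha$ in the normalised Hermite polynomials of $\xi_n=u(e_n)$, $n\ge1$. Then $\cE(G)=\sum_\alpha E_\alpha G_\alpha^2$, where $E_\alpha=\sum_n\alpha_n\kappa_n^2$. Let $K=\lceil s^{-1/2}\rceil$, and define
\[
F=\phi(\xi_1,\dots,\xi_K)=\sum_{\alpha:\ \alpha_n=0\text{ for }n>K}e^{-sE_\alpha}G_\alpha H_\alpha .
\]
The omitted indices have $E_\alpha\gtrsim1/s$. In the notation of Lemma~\ref{l.stream}, it follows that
\begin{equation}\label{e.smooth}
\|\Gamma(\chi)g-F\|_2^2+s\,\E|v|^2+s^2\,\E|\mathsf H|^2\lesssim\mathsf D .
\end{equation}
By Mehler's formula, $\phi$ has bounded derivatives of all orders, and $\||v|+|\mathsf H|\|_4\le t^{-C}\|g\|_4$ for an absolute constant $C$.

\smallskip\noindent\emph{Step 2: the truncated operator.}
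Lemma~\ref{l.stream} and \eqref{e.smooth} give
\[
t^2\|\cA_VF\|_2^2\lesssim t^{2-\eta}s^{-5/3}\,\mathsf D+t^N\|g\|_4^2\le\mathsf D+t^N\|g\|_4^2 .
\]
The last inequality is where the exponent $6/5$ is needed.

\smallskip\noindent\emph{Step 3: the remainder.}
Let $\delta=2^{-j}\le t^{2/3}$, so that $\delta K\le2t^{1/15}$. Any $e\in V$ satisfies $\|e''\|_{L^2(J)}\lesssim K\|e'\|_{L^2}$ and $\|e'\|_\infty\lesssim K^{1/2}\|e'\|_{L^2}$. The standard interpolation inequality on each cell gives
\[
\delta\|e'\|_{L^2}\lesssim\|e-\pi_je\|_{L^2}+\delta^2\|e''\|_{L^2(J)},
\]
and the last term may be absorbed into the left side. Hence $\|e-\pi_je\|_\infty\le\delta\|e'\|_\infty\lesssim K^{1/2}\|e-\pi_je\|_{L^2}$. Since $p_j-\pi_j$ is the projection onto $(1-\pi_j)V$, we conclude that $p_j(x,x)\lesssim2^j+K\lesssim2^j$.

The Gaussian trigonometric polynomial $u_V$ has variance at most $K\le2t^{-3/5}$ at each point. So $\sup u_V^2\le t^{-2/3}$ outside an event of probability $O(t^N)$. Also $\int\psi^2\lesssim|v|^2$. In Proposition~\ref{p.galerkin}, therefore,
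\[
B_2^2\lesssim\E|v|^2+t^N\|g\|_4^2,\qquad B_3\lesssim t^{-C}\|g\|_4 .
\]
As $t^{4/3-2\eta}\le s$, that proposition and Step 2 give $\DK(t;F)\lesssim\mathsf D+t^N\|g\|_4^2$. Conclude by \eqref{e.smooth}.
\end{proof}

\section{From observables to exceptional times}\label{s.sets}

In this section $X$ denotes either of the stationary processes $h$ and $Z$, and $D_X$ denotes $\DK$ or $\DE$ accordingly. We let $d_X(A)$ be the essential supremum of $\dim\cT(X,A)$, and we define $\dk(A)=d_h(A)$. Section~\ref{s.general} shows that this is the constant in Theorem~\ref{t.main}.

\subsection{Three lemmas}

\begin{lemma}\label{l.compact}
For Borel $A$, we have $d_X(A)=\sup d_X(A_0)$, where the supremum is over compact $A_0\subseteq A$. The same approximation holds for the probability of visiting $A$ during $[0,1]$.
\end{lemma}

\begin{proof}
Suppose that $d_X(A)\ge0$, and let $\gamma=0$ or $0<\gamma<d_X(A)$. By Frostman's lemma, with positive probability $\cT(X,A)$ carries a probability measure $m$ with $\sup_Im(I)/|I|^\gamma<\infty$, where $I$ ranges over intervals. This is a Borel condition on $(X,m)$. By the Jankov--von Neumann theorem we may select $m$ measurably, setting $m=0$ when none exists. The measure $B\mapsto\E\,m(\cT(X,B))$ on $\cC$ charges $A$, and so it charges a compact $A_0\subseteq A$. Then $d_X(A_0)\ge\gamma$. For the second claim, select a visiting time measurably and use the inner regularity of the law of $X$ at that time.
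\end{proof}

Fix a compact set $A_0\subset\cC$, with open $1/n$-neighbourhood $U_n$, and fix $\alpha\in(0,1]$. Let $\sigma$ be an $\alpha$-stable subordinator, independent of $X$, with $\E e^{-\sigma_s}=e^{-s}$. When $\alpha=1$ this means $\sigma_s=s$. Define the \emph{potentials}
\[
g_n(X_0)=\E[e^{-\tau_n}\mid X_0],\qquad\tau_n=\inf\{\sigma_s:s\ge0,\ X_{\sigma_s}\in U_n\}.
\]
They take values in $[0,1]$, and $g_n=1$ on $U_n$.

\begin{lemma}\label{l.pot}
For $t\le1$, we have $D_X(t;g_n)\lesssim t^\alpha\,\E_\nu g_n$. If $d_X(A_0)<1-\alpha$, then $\E_\nu g_n\to0$.
\end{lemma}

\begin{proof}
Let $g=g_n$ and $\bar g(X_0)=\E[e^{-\sigma_s}g(X_{\sigma_s})\mid X_0]$. The Markov property gives $\bar g\le g$, and stationarity gives $\E_\nu\bar g=e^{-s}\E_\nu g$. Therefore
\[
\E\big[e^{-\sigma_s}D_X(\sigma_s;g)\big]\le\ip g{g-\bar g}\le\E_\nu[g-\bar g]\le s\,\E_\nu g .
\]
This proves the first claim when $\alpha=1$. When $\alpha<1$, take $s=t^\alpha$, so that $\sigma_s$ has density at least $c/t$ on $[t,3t]$. Averaging the inequality $D_X(t;g)\le2D_X(r;g)+2D_X(r+t;g)$ over $r\in[t,2t]$ gives the claim.

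Now suppose that $d_X(A_0)<1-\alpha$. Then $\nu(A_0)=0$ by Fubini's theorem. If the increasing sequence $\tau_n$ has a finite limit, path continuity shows that this limit lies both in $\cT(X,A_0)$ and in the closed range of $\sigma$. When $\alpha=1$, the first set is empty. When $\alpha<1$, the closed range meets $[x,x+r]$ with probability $O((r/x)^{1-\alpha})$, so it almost surely misses an independent subset of $(0,\infty)$ of dimension below $1-\alpha$. Hence $\tau_n\to\infty$.
\end{proof}

\begin{lemma}\label{l.chain}
Suppose that functions $g_n$ satisfy $0\le g_n\le1$, $g_n=1$ almost everywhere on $U_n$, and $\E_\nu g_n\to0$. Suppose also that $D_X(t;g_n)\le Ct^\beta$ for all $n$ and $t\le1$. Then $d_X(A_0)\le1-\beta$. In particular, $\cT(X,A_0)$ is almost surely empty if $\beta>1$.
\end{lemma}

\begin{proof}
By stationarity it suffices to consider times in $[0,1)$. Let
\[
S_{n,j}=\sum_{0\le i<2^j}\big(g_n(X_{(i+1)2^{-j}})-g_n(X_{i2^{-j}})\big)^2,\qquad\text{so that}\quad\E S_{n,j}\le C'2^j\min\{2^{-\beta j},\E_\nu g_n\}.
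\]
Take $\gamma\ge0$ with $\gamma>1-\beta$. Suppose that $\cT(X,A_0)\cap[0,1)$ carries a probability measure $m$ with $m(I)\le M|I|^\gamma$ for all intervals $I$. When $\gamma=0$, any point mass will do.

Write $t_j=2^{-j}\lfloor2^jt\rfloor$. If $X_t\in A_0$, then $g_n(X_{t_j})=1$ for all large $j$. Telescope in $j$, integrate against $m$, and apply the Cauchy--Schwarz inequality at each level. Since $\sum_Im(I)^2\le M2^{-\gamma j}$ for the dyadic intervals of length $2^{-j}$, we get
\begin{equation}\label{e.chaining}
1\le g_n(X_0)+M^{1/2}\sum_{j\ge0}2^{-\gamma j/2}S_{n,j}^{1/2}.
\end{equation}
By dominated convergence, both $g_n(X_0)$ and the sum tend to zero in $L^1$ as $n\to\infty$. So almost surely no such $m$ exists, and Frostman's lemma completes the proof.
\end{proof}

\subsection{The stationary case of the main results}

\begin{proof}[Proof of Theorem~\ref{t.main}(1)--(3) for $h$]
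By Lemma~\ref{l.compact}, it suffices to bound dimensions from above for compact sets $A_0\subseteq A$.

Suppose that $d<1-\alpha$ with $\alpha\in(0,1]$, and let $g_n$ be the potentials of $A_0$ for $Z$. The functions $\Gamma(\chi)g_n$ take values in $[0,1]$, equal one on $U_n$, and have means tending to zero. By Lemma~\ref{l.pot} and Proposition~\ref{p.upper},
\[
\DK(t;\Gamma(\chi)g_n)\lesssim t^{(6/5-\eta)\alpha}.
\]
Lemma~\ref{l.chain} gives $\dk(A)\le1-6\alpha/5$. If $d<1/6$ we may take $\alpha>5/6$, which proves (1). Letting $\alpha\uparrow1-d$ proves (2), the case $d=1$ being trivial.

Suppose instead that $\dk(A)<1-\alpha$, and let $g_n$ be the potentials of $A_0$ for $h$. On the event in \eqref{e.couple}, the values of $e^{-\tau_n}$ for $h$ and $h'$ differ by at most $\exp(-L^{1/2})$. So $\loc_L(g_n)\lesssim L^{-N}$, uniformly in $n$. By Lemma~\ref{l.pot} and \eqref{e.lowergen},
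\[
\DE(s;g_n)\lesssim s^{(3/4-\eta)\alpha}.
\]
Lemma~\ref{l.chain} gives $d\le1-3\alpha/4$. Thus, if $d>1/4$, then $\dk(A)\ge1-\alpha$ for every $\alpha\in(4(1-d)/3,1]$. This is (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.hit} for $h$]
Let $p$ be the probability that $Z$ visits $A$ during $[0,1]$. Let $g_n$ be the potentials for $Z$ of a compact set $A_0\subseteq A$, with $\alpha=1$, and put $p_n=\E_\nu g_n$. The times $\tau_n$ increase to the hitting time of $A_0$, so $\lim p_n\le\sum_{k\ge0}e^{-k}p\le2p$.

Form the sums $S_{n,j}$ for the process $h$ and the functions $\Gamma(\chi)g_n$. Lemma~\ref{l.pot}, Proposition~\ref{p.upper} and the trivial bound $\DK(t;\Gamma(\chi)g_n)\le2p_n$ give
\[
\E S_{n,j}\lesssim2^{-j/10}p_n+2^j\min\{p_n,2^{-Nj}\}.
\]
If $h$ visits $A_0$ during $[0,1]$, then \eqref{e.chaining} holds for these functions with $\gamma=0$ and $M=1$. The right side of that inequality has $L^2$ norm $O(p_n^{1/2-1/(2N)})$. So the visit has probability $O(p_n^{1-1/N})$. Let $n\to\infty$ and use Lemma~\ref{l.compact}.
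\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.crit}]
Restricting $\mu$ only decreases $\rho_j$, so we may assume that $\mu$ is carried by a compact $A_0\subseteq A$. Suppose that $\de(A_0)<1-\alpha$ for some $\alpha\in(\gamma/2,1]$, and let $g_n$ be the potentials for $Z$.

Brownian motion conditioned to agree with a given path of $A_0$ on $2^{-j}\Z\cap[-1,1]$ lies in $U_n$ with probability tending to one as $j\to\infty$. Hence $\liminf_j\ip{\rho_j}{g_n}\ge\mu(A_0)$. On the other hand, $\Pi_{i-1}\rho_i=\rho_{i-1}$, so Lemmas~\ref{l.grid} and~\ref{l.pot} give
\[
\ip{\rho_j}{g_n}=\ip{\rho_0}{g_n}+\sum_{i=1}^j\ip{\rho_i-\rho_{i-1}}{g_n-\Pi_{i-1}g_n}\le C'(\E_\nu g_n)^{1/2}\sum_{i\ge0}2^{(\gamma/2-\alpha)i}.
\]
The right side tends to zero as $n\to\infty$, a contradiction. Thus $\de(A)\ge1-\gamma/2$. The bound on $\dk(A)$ follows from Theorem~\ref{t.main}(3).
\end{proof}

\section{General initial conditions}\label{s.general}

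The next proposition completes the proof of Theorem~\ref{t.main}. Its first half uses absolute continuity in a way similar to the transfer principle of \cite{D1}.

\begin{proposition}
For admissible $f$ and Borel $A$, almost surely $\dim\cT(h^f,A)=\dk(A)$.
\end{proposition}

\begin{proof}
\emph{Upper bound.} Let $\varphi$ be a continuous random profile, independent of $\cL$, that grows at most linearly from above. For an integer $L\ge2$, let $h^L$ be defined by \eqref{e.var} with initial condition $\varphi$ and with $x$ restricted to $[-L,L]$. For $|x|\ge L$, set
\[
\beta_L(x)=\inf_{|y|\le1,\ 0<t\le1}\big(h^L_t(y)-\cL(x,0;y,t)\big).
\]
By \eqref{e.shape}, $\beta_L$ is continuous and $\beta_L(x)\ge x^2/2-C$, with a random $C$ that does not depend on $L$. If $\varphi(x)\le\beta_L(x)$ for all $|x|\ge L$, then $h^\varphi=h^L$ on $[-1,1]\times(0,1]$. Consider the event
\[
E_L=\big\{\varphi(\pm L)<\beta_L(\pm L),\ \dim\big(\cT(h^L,A)\cap(0,1]\big)>\dk(A)\big\}.
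\]
It is determined by $\cL$ and the increments of $\varphi$ in $[-L,L]$.

Suppose that $\varphi$ has law $\nu$. Given these data, on $E_L$, the Brownian motion stays below $\beta_L$ outside $(-L,L)$ with positive probability. The definition of $\dk(A)$ therefore forces $\P(E_L)=0$. By (L4), the event $E_L$ is also null when $\varphi$ has the law of $h^f_{t_0}$ with $t_0>0$. For this $\varphi$, almost surely $\varphi(x)<\beta_L(x)$ for all $|x|\ge L$ once $L$ is large. By the Markov property, $\cT(h^f,A)\cap(t_0,t_0+1]$ has dimension at most $\dk(A)$. Take a union over rational $t_0$.

\smallskip
\emph{Lower bound.} Start the evolution from $f$ at time $s$, and let $s\to-\infty$. By \eqref{e.shape} and admissibility, the maximisers for endpoints in a fixed compact subset of $\R^2$ are $o(|s|)$, uniformly. Apply (L5) to a maximiser for $q$. This shows that the height at $p$ minus the height at $q$ is eventually at least $\mathfrak B(p,q)$. A maximiser for $p$ gives the opposite inequality. So on every compact set the height differences eventually equal $\mathfrak B$.

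This conclusion applies in particular to an independent Brownian initial condition. Hence the process $\bar h_t(y)=\mathfrak B((y,t),(0,t))$ has the law of $h$, modulo constants. It is a function of $\cL$ that commutes with time shifts, so it is ergodic, because $\cL$ has independent increments.

Assume that $\dk(A)\ge0$, and let $\gamma=0$ or $0<\gamma<\dk(A)$. By ergodicity, the probability that $\dim(\cT(\bar h,A)\cap(0,a])\ge\gamma$ tends to one as $a\to\infty$. By the coupling just described, this probability is a lower bound for $\P(\dim\cT(h^f,A)\ge\gamma)$ for each $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.hit} for $h^{\mathrm{nw}}$]
Let $p$ be the probability that $Z$ visits $A$ during $[0,1]$, and let $\theta\in(0,1]$. Let $k(\varphi)$ be the probability that the evolution from $\varphi$, with starting points restricted to $[-2,2]$, visits $A$ during $[0,\theta]$. This is an $\cF_2$-measurable function with values in $[0,1]$.

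By Lemma~\ref{l.loc}, the restriction affects the evolution on $[-1,1]\times[0,\theta]$ with probability $O(\theta^N)$. This holds when $\varphi$ is Brownian and, by \eqref{e.shape}, when $\varphi$ has the law of $h^{\mathrm{nw}}_{t_0}$, uniformly in $t_0\in[1,2]$. The stationary case thus gives $\E_\nu k\lesssim p^{1-\eta}+\theta^N$. By (L4), scaling and H\"older's inequality, $\E k(h^{\mathrm{nw}}_{t_0})\lesssim(\E_\nu k)^{1-\eta}$. Covering $[1,2]$ by intervals of length $\theta$, we find that
\[
\P\big(\exists\,t\in[1,2]:h^{\mathrm{nw}}_t\in A\big)\lesssim\theta^{-1}\big(p^{1-\eta}+\theta^N\big)^{1-\eta}.
\]
Take $N\ge1/\eta$ and $\theta=p^\eta$, or let $\theta\to0$ if $p=0$. The resulting bound is $O(p^{1-3\eta})$.
\end{proof}

\appendix
\section{Optimality of the exponents}\label{a.opt}

We complete the proof of Theorem~\ref{t.forms}, taking $N=2$.

For the exponent $4/3$, let $g=u(e)$ with $e\ne0$ smooth and supported in $[-1,1]$. Then $\DK(t;g)=O(t^{4/3})$ by Lemma~\ref{l.two}, whereas $\DE(s;g)\ge cs$ for $s\le1$. So \eqref{e.lower} fails with any exponent below $4/3$.

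For the exponent $6/5$, we construct an observable in which many small rotations add up. Consider the two modes $\sqrt2\sin(\pi x)$ and $\sqrt2\sin(2\pi x)$ on $[0,1]$. The truncated Burgers operator for their span is a polynomial vector field $b(z)\cdot\nabla$ on $\R^2$, and $b_2(z)$ is a nonzero multiple of $z_1^2-1$. Choose a nonzero smooth function $\vartheta:\R^2\to[0,1]$ with compact support in $\{b_2>0\}$. Define
\[
\Phi(z)=\big(\cos\vartheta(z),\ e^{\mathrm iz_2}\sin\vartheta(z)\big)\in\mathbb C^2 .
\]
This is a unit vector. For a standard Gaussian $z$, and the Hermitian inner product that is linear in its second argument,
\[
\E\ip\Phi{b\cdot\nabla\Phi}=\mathrm i\kappa,\qquad\kappa=\E[b_2\sin^2\vartheta]>0 .
\]

Let $m$ be a large power of two. Place an $L^2$-normalised copy of the two modes on each of the $m$ cells of length $1/m$ in $[0,1]$. Let $V$ be their span, and let $\xi^l\in\R^2$ be the coordinates belonging to cell $l$. Then $\cA_V=m^{3/2}\sum_lb(\xi^l)\cdot\nabla_l$. The unit vector $G=\bigotimes_{l=1}^m\Phi(\xi^l)$ satisfies
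\begin{equation}\label{e.phase}
\E\ip G{\cA_VG}=\mathrm i\kappa m^{5/2},\qquad\|\cA_VG\|_2\lesssim m^{5/2}.
\end{equation}

To obtain real observables, regard $(\mathbb C^2)^{\otimes m}$ as a real Euclidean space, let $\omega$ be an independent standard Gaussian vector in it, and put $F_\omega=\operatorname{Re}\ip\omega G$. Averaging over $\omega$ turns squared $L^2$ norms for $F_\omega$ into those for $G$. On cell $l$, we have $|\psi|\lesssim m^{3/2}|\nabla_lF_\omega|$ and $\int u_V^2=|\xi^l|^2$. If $2^j\ge m$, then also $\int p_j(x,x)\,dx\le2^j/m+2$ over that cell. Hence
\[
2^{-j}\int\psi^2\big(p_j(x,x)+u_V^2\big)\,dx\lesssim m^2\sum_l|\nabla_lF_\omega|^2(1+|\xi^l|^2).
\]
Set $t=m^{-5/2}$. Since $\nabla\Phi$ is bounded and $\cE(F_\omega)=\E_\nu\int\psi^2$, we obtain
\[
\E_\omega B_2^2\le\E_\omega B_3^2\lesssim m^3,\qquad\E_\omega\cE(F_\omega)\lesssim m^3,\qquad\E_\omega\|F_\omega\|_4^2\le\sqrt3 .
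\]
Proposition~\ref{p.galerkin}, averaged over $\omega$, now gives
\[
\Big\|G(h_t)-G(h_0)-\lambda\int_0^t\cA_VG(h_r)\,dr\Big\|_2^2\lesssim t^{4/3-2\eta}m^3=m^{-1/3+5\eta}\longrightarrow0 .
\]
Let $\Delta_m=\sup_{r\le t}\|G(h_r)-G(h_0)\|_2$. Take the inner product of the last approximation with $G(h_0)$, and take expectations. By \eqref{e.phase},
\[
\E\ip{G(h_0)}{\cA_VG(h_r)}=m^{5/2}\big(\mathrm i\kappa+O(\Delta_m)\big)\quad\text{for }r\le t .
\]
It follows that $|\lambda|\kappa\le C\Delta_m+o(1)$, so $\Delta_m$ is bounded away from zero.

Suppose that \eqref{e.upper} held with an exponent $a>6/5$. Apply it to $F_\omega$ at each time $r\le t$, use $\DE(s;F_\omega)\le s\,\cE(F_\omega)$, and average over $\omega$. This would give $\Delta_m^2\lesssim m^{3-5a/2}+m^{-5}\to0$, a contradiction. \qed

\end{document}
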